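# Liouville fillings of lens spaces and of all prequantization bundles of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(B,\omega)$ be any closed integral symplectic manifold. We prove that, for all large $k$, the prequantization bundle of $k\omega$ is Liouville fillable, and that the filling can be taken to be the disc bundle. In particular the standard contact lens spaces $S^{2n-1}/\mathbb Z_k$ are Liouville fillable in every dimension for large $k$. In dimension five $k\ge4$ suffices. For $n\ge3$ these lens spaces are links of rigid singularities and have no Weinstein filling. More generally, the contact toric manifold whose moment cone is the cone over a large multiple of a lattice Delzant polytope is Liouville fillable.

## 1. Introduction

### 1.1. The problem

Lerman's convexity theorem [L1], later extended by Chiang and Karshon [CK], attaches a convex polyhedral cone to a torus action on a contact manifold. It was a step towards the classification of contact toric manifolds [L2]. That classification was motivated by toric integrable geodesic flows, and hence by the question of which contact toric manifolds bound cotangent disc bundles. The general form of this question asks which of them bound exact symplectic manifolds at all.

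A *Liouville filling*, or *exact filling*, of a contact manifold $(Y,\xi)$ is a compact manifold $W$ with $\partial W=Y$ and a 1-form $\lambda$ such that $d\lambda$ is symplectic, the vector field $d\lambda$-dual to $\lambda$ points outward along $Y$, and $\ker\lambda|_Y=\xi$. Weinstein fillings, equivalently Stein fillings, are special Liouville fillings.

The basic contact toric manifolds are prequantization bundles. Let $(B,\omega)$ be a closed connected integral symplectic manifold of dimension $2m\ge 2$. Let $V\to B$ be a Hermitian line bundle with a unitary connection of curvature $2\pi i\,\omega$, so that $c_1(V)=-[\omega]$. Write $X_k$ for the total space of $V^{\otimes k}$ and $Y_k$ for its circle bundle. The connection form $\alpha$ satisfies $d\alpha=k\omega$ and is a contact form on $Y_k$. This is the *prequantization*, or *Boothby–Wang*, bundle of $k\omega$. For $B=\mathbb{CP}^m$ it is the standard lens space $S^{2m+1}/\mathbb Z_k$, with $\mathbb Z_k$ acting by scalars.

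Let $r=\pi|w|^2$, where $w$ is the fibre coordinate, and put $\lambda_{\rm can}=r\alpha$. The form $d\lambda_{\rm can}$ on $X_k$ is exact but degenerates along the zero section. The form $d\lambda_{\rm can}+k\omega$ is symplectic but not exact.

### 1.2. What was known

*Non-exact fillings exist.* The form $d\lambda_{\rm can}+k\omega$ makes the disc bundle a strong filling of $Y_k$. Marinković [Ma], using [NP], showed that all contact toric manifolds of dimension at least five are weakly fillable, and strongly fillable if the action is not free.

*Exact fillings were known for special bases.* They are classical when $B$ is a surface; see for instance [BO]. They also exist when $(B,k\omega)$ is given as a hyperplane section of a larger symplectic manifold [Gi].

*For $m\ge2$ the main results were obstructions.*

- Oba [O] proved that $Y_k$ has no Stein fillable contact structure when $k>\int_B\omega^m$. This answered a question of Eliashberg in the negative. For lens spaces see also [EKP, Z2].
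- Eliashberg conjectured that $\mathbb{RP}^{2m+1}$ has no Liouville filling. Zhou proved this in [Z2], after partial results in [Z1, GN].
- Zhou conjectured the same for links of all isolated terminal quotient singularities, and proved it in dimension five and in many other cases [Z1, Z2].

These statements parallel Schlessinger's theorem [Sch] that isolated quotient singularities of complex dimension at least three are rigid. To my knowledge, no link of such a singularity was known to be Liouville fillable.

Contact manifolds that are Liouville but not Weinstein fillable were first found by Bowden [Bo] and, in higher dimensions, by Bowden, Crowley and Stipsicz [BCS]. Those constructions start from the special Liouville domains with disconnected boundary of [Mc, MNW].

### 1.3. Results

For Liouville fillings, the situation in large degree is the opposite of Oba's theorem.

**Theorem A.** *For every closed integral symplectic manifold $(B,\omega)$ there is $k_0$ such that, for all $k\ge k_0$, the disc bundle of $V^{\otimes k}$ is a Liouville filling of $(Y_k,\ker\alpha)$.*

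*More precisely, there is a smooth family of 1-forms $\lambda_\tau$ on $X_k$, $\tau\in[0,1]$, equal to $\lambda_{\rm can}$ outside a fixed compact set, such that $\lambda_1=\lambda_{\rm can}$ and $d\lambda_\tau+\tau k\omega$ is symplectic for every $\tau\in[0,1]$.*

The first statement follows from the second by restricting $\lambda_0$ to $\{r\le R\}$ for large $R$. In dimension five we obtain a uniform explicit bound.

**Theorem B.** *If $(B,\omega)$ is a Kähler surface and the holomorphic line bundle $V^*$ is globally generated, then Theorem A holds with $k_0=4$.*

**Corollary C (lens spaces).** *The standard lens space $S^5/\mathbb Z_k$ is Liouville fillable for every $k\ge4$. For every $n\ge3$, the standard lens space $S^{2n-1}/\mathbb Z_k$ is Liouville fillable for all large $k$. None of these has a Weinstein filling.*

So the analogue of Schlessinger's theorem fails for Liouville fillings in every dimension, and the word "terminal" cannot be removed from Zhou's conjecture.

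**Corollary D (moment cones).** *Let $\Delta\subset\mathbb R^m$, $m\ge2$, be a Delzant polytope with integral vertices. The contact toric manifold with moment cone $\mathbb R_{\ge0}\cdot(k\Delta\times\{1\})$ is Liouville fillable for all large $k$, and for all $k\geq4$ if $m=2$. It is not Weinstein fillable when $k>m!\,\mathrm{vol}(\Delta)$.*

**Corollary E (hyperplane sections).** *For $k\ge k_0$, the closed manifold $M=\mathbb P(V^{\otimes k}\oplus\mathbb C)$ has a symplectic form $\Omega$ for which $(B,k\omega)$ is a symplectic submanifold Poincaré dual to $[\Omega]$. The form $\Omega$ is deformation equivalent to the standard one. If $m\ge2$, the conclusions of both the Lefschetz hyperplane theorem and the hard Lefschetz theorem fail.*

Thus every closed integral symplectic manifold is, after scaling, a symplectic hyperplane section. Also, the toric symplectic form on $\mathbb P(\mathcal O(-4)\oplus\mathcal O)\to\mathbb{CP}^2$ deforms to a symplectic form that is not Kähler for any complex structure.

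### 1.4. The method

The proofs use no pseudoholomorphic curves. There are three ideas.

1. Adding a holomorphic 1-form $a$ with values in the dual bundle contributes a semipositive term $\frac i2a\wedge\bar a$ along the base, and this term need not be closed. It has complex rank one. That suffices over a curve. It also suffices over a complex surface if the foliation $\ker a$ carries no closed positive current (§3).
2. Over tori we add one elliptic curve at a time. A twist of degree $N$ yields a gain of order $\sqrt N$ at a cost of order $\log^2N$ (§4).
3. On a general $B$, the form $\omega$ is almost exact near the codimension-one skeleton of a suitable triangulation. Inside each top simplex we insert the torus solution at scale $k^{-1/2}$ (§5).

The first idea is related to J. Lee's use of holomorphic 2-forms to perturb away curves [Le], and to Mitsumatsu's Liouville structures from Anosov flows [Mi]. The duality argument in §3 is that of Sullivan [Su] and Harvey–Lawson [HL]. The computation in §4 refines Thurston's construction of symplectic forms on fibrations [Th].

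## 2. Three lemmas

In this section and in §4, $V$ denotes any Hermitian line bundle with a unitary connection over a closed manifold, and $X$ is its total space. In a local unitary frame $\nabla=d+2\pi iA$. We call $\Theta=dA$ the *curvature*, and assume it is symplectic. Pullbacks to $X$ are suppressed.

Let $\mu_\zeta$ be fibrewise multiplication by $\zeta\in\mathbb C^*$, and let $Z$ generate the flow $\mu_{e^{2\pi is}}$. Then $\alpha(Z)=1$ and $d\alpha=\Theta$. The forms $\lambda_{\rm can}=r\alpha$ and $dr\wedge\alpha$ are smooth on all of $X$, and

$$
d\lambda_{\rm can}+\varepsilon\Theta=dr\wedge\alpha+(r+\varepsilon)\Theta,\qquad dr\wedge\alpha=\tfrac i2\nabla w\wedge\overline{\nabla w}.\tag{2.1}
$$

For a nondegenerate 2-form $\Omega$ in dimension $2n$, define a pairing of covectors by

$$
\Pi_\Omega(u,v)\,\Omega^n=n\,u\wedge v\wedge\Omega^{n-1}.
$$

The form (2.1) is nondegenerate where $r+\varepsilon>0$. Its pairing on covectors from the base is $\Pi_\Theta/(r+\varepsilon)$.

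**Lemma 2.1.** *Let $\Omega$ be a nondegenerate 2-form on a vector space $U$, and let $u_1,u_2\in U^*$. On $U\oplus\mathbb R^2$ put*

$$
\Omega'=\Omega+dx\wedge u_1+dy\wedge u_2+h\,dx\wedge dy,\qquad K=h-\Pi_\Omega(u_1,u_2).
$$

*If $K>0$, then $\Omega'$ is nondegenerate and $\Pi_{\Omega'}(dx,dy)=1/K$.*

*Proof.* If $\dim U=2n$, expansion gives $(\Omega')^{n+1}=(n+1)K\,\Omega^n\wedge dx\wedge dy$. Both claims follow. ∎

A $V^*$-valued 1-form $a$ on the base defines a complex 1-form $wa$ on $X$. Using the Hermitian metric, it also defines a real 2-form $\frac i2a\wedge\bar a$ on the base. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

**Lemma 2.2 (cutting off).** *Let $\nu=\operatorname{Re}(wa)+\beta$, where $\beta$ is a real 1-form on the base and $(a,\beta)$ ranges over a $C^1$-bounded set. For all large $R$ and all $\varepsilon\ge0$, the form*

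$$
\Omega=d\lambda_{\rm can}+\varepsilon\Theta+d\Big(\chi\big(\tfrac{r+\varepsilon}R\big)\nu\Big)
$$

*is nondegenerate on $\{r+\varepsilon\ge R/2\}$. If $b_1,b_2$ are fixed 1-forms on the base with $\Pi_\Theta(b_1,b_2)>0$, then for large $R$ also $\Pi_\Omega(b_1,b_2)>0$ on this set.*

*Proof.* Put $\varepsilon'=\varepsilon/R$. Then

$$
R^{-1}\mu_{\sqrt R}^*\Omega=d\lambda_{\rm can}+\varepsilon'\Theta+d\Big(\chi(r+\varepsilon')\big(R^{-1/2}\operatorname{Re}(wa)+R^{-1}\beta\big)\Big).
$$

The last term vanishes for $r+\varepsilon'\ge1$. As $R\to\infty$, it tends uniformly to zero on the compact set of points and parameters with $\frac12\le r+\varepsilon'\le1$. Now use (2.1). ∎

If $\Theta$ is a Kähler form, the connection makes $V$ holomorphic. We call a real 2-form $\gamma$ on the base *positive* if $\gamma(v,Jv)>0$ for all $v\neq0$. This depends only on the $(1,1)$-part of $\gamma$, and it implies that $\gamma$ is nondegenerate. Inequalities between 2-forms are meant in this sense.

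**Lemma 2.3.** *Suppose $\Theta$ is Kähler, $a$ is a holomorphic $V^*$-valued 1-form, $\varepsilon\geq 0$, and $\varepsilon\Theta+d\beta+\frac i2a\wedge\bar a$ is positive. Then*

$$
\Omega=d\lambda_{\rm can}+\varepsilon\Theta+d\big(\operatorname{Re}(wa)+\beta\big)
$$

*is symplectic on $X$. If the base is a curve with local coordinate $x+iy$, then $\Pi_\Omega(dx,dy)>0$.*

*Proof.* We have $d(wa)=\nabla w\wedge a+w\,d^\nabla a$. Since $a$ is holomorphic, $d^\nabla a$ has type $(2,0)$. Put $\vartheta=\nabla w+i\bar a$. Then

$$
\tfrac i2\vartheta\wedge\bar\vartheta=\tfrac i2\nabla w\wedge\overline{\nabla w}+\operatorname{Re}(\nabla w\wedge a)-\tfrac i2a\wedge\bar a .
$$

Hence $\Omega=\frac i2\vartheta\wedge\bar\vartheta+H$, where

$$
H=(r+\varepsilon)\Theta+d\beta+\tfrac i2a\wedge\bar a+\operatorname{Re}(w\,d^\nabla a).
$$

At each point of $X$, the form $H$ is pulled back from the tangent space of the base. Its last term has no $(1,1)$-part, so $H$ is positive. The real and imaginary parts of $\vartheta$ complete a coframe of the base to a coframe of $X$. So $\Omega$ is a direct sum of two nondegenerate forms, and $\Pi_\Omega=\Pi_H$ on covectors from the base. ∎

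## 3. Proof of Theorem B

A holomorphic foliation of degree $d$ on $\mathbb{CP}^2$ is given by a section $a_0\in H^0(\Omega^1(d+2))$ with isolated zeros. We use two known facts, both stated in the introduction of [DNS].

- (Jouanolou [J], Lins Neto–Soares [LS].) For every $d\ge2$ there is a foliation of degree $d$ with only hyperbolic singularities and no invariant algebraic curve.
- (Brunella [Br].) For such a foliation there is no nonzero closed positive $(1,1)$-current $\Gamma$ with $\Gamma\wedge a_0=0$.

Let $k\ge4$, and take such an $a_0$ with $d=k-2$. Give $\mathcal O(k)$ the Fubini–Study metric.

**Step 1: there is a real 1-form $\beta_0$ on $\mathbb{CP}^2$ with $d\beta_0+\frac i2a_0\wedge\bar a_0$ positive.**

Suppose not. In the space of continuous real $(1,1)$-forms, the open convex cone of positive forms is then disjoint from the affine subspace

$$
\big\{\tfrac i2a_0\wedge\bar a_0+(d\beta)^{1,1}:\ \beta\text{ a smooth real 1-form}\big\}.
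$$

By the Hahn–Banach theorem there is a continuous functional $\Gamma$ that is positive on the cone and nonpositive on the subspace. Thus $\Gamma$ is a nonzero positive current. It vanishes on every $(d\beta)^{1,1}$, so it is closed. Also $\Gamma(ia_0\wedge\bar a_0)\le0$, and positivity forces equality. The Cauchy–Schwarz inequality now gives $\Gamma\wedge a_0=0$, a contradiction.

**Step 2: passing to $B$.**

Three general sections of $V^*$ have no common zero. They define a holomorphic map $F:B\to\mathbb{CP}^2$ with $F^*\mathcal O(1)\cong V^*$. Write $\omega-F^*\omega_{FS}=d\beta_1$. Choose $\delta>0$ with $d\beta_0+\frac i2a_0\wedge\bar a_0\ge\delta\,\omega_{FS}$, and put

$$
a=C\,F^*a_0,\qquad\beta=F^*\beta_0+\delta\beta_1 .
$$

The given metric on $V^*$ is comparable to the pulled-back one. So for a large constant $C$ we have $\frac i2a\wedge\bar a\ge F^*(\frac i2a_0\wedge\bar a_0)$, and therefore

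$$
d\beta+\tfrac i2a\wedge\bar a\ \ge\ \delta F^*\omega_{FS}+\delta\,d\beta_1=\delta\omega .
$$

**Step 3: the forms.**

On $X_k$ put

$$
\lambda_\tau=\lambda_{\rm can}+\chi\big(\tfrac{r+\tau}R\big)\Big((1-\tau)\operatorname{Re}(wa)+(1-\tau)^2\beta\Big).
$$

Apply §2 with $\Theta=k\omega$ and $\varepsilon=\tau$. The form $d\lambda_\tau+\tau k\omega$ is nondegenerate where $r+\tau\le R/2$ by Lemma 2.3. For large $R$ it is nondegenerate elsewhere by Lemma 2.2. ∎

## 4. Models over tori

Let $E=\mathbb R^2/\mathbb Z^2$. We consider line bundles $V$ over $T=E^m$ with curvature of the form

$$
\Theta=\sum_{j=1}^m\theta_j(x_j,y_j)\,dx_j\wedge dy_j,\qquad\theta_j>0.\tag{4.1}
$$

Put $b_1=dx_m$ and $b_2=dy_m$. The induction on $m$ needs a family of solutions that is equivariant under rotating and scaling the fibre.

**Definition 4.1.** A *model of rank $q$* on $(T,V)$ is a smooth family of 1-forms $\eta_{c,\varepsilon}$ on $X$, indexed by $c\in\mathbb C^q\setminus\{0\}$ and $\varepsilon\ge0$, such that:

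- **(M1)** $\mu_\zeta^*\,\eta_{\zeta c,|\zeta|^2\varepsilon}=|\zeta|^2\eta_{c,\varepsilon}$ for all $\zeta\in\mathbb C^*$;
- **(M2)** $\eta_{c,\varepsilon}=0$ where $r+\varepsilon\ge|c|^2$;
- **(M3)** $\Omega_{c,\varepsilon}:=d\lambda_{\rm can}+\varepsilon\Theta+d\eta_{c,\varepsilon}$ is symplectic;
- **(M4)** $\Pi_{\Omega_{c,\varepsilon}}(b_1,b_2)>0$.

For fixed $c$, the forms $\Omega_{c,\varepsilon}$ connect an exact symplectic form, at $\varepsilon=0$, to the standard form, at $\varepsilon=|c|^2$.

**Proposition 4.2.** *For all $m,q\ge1$ there is a bundle over $E^m$, with curvature of the form (4.1), that has a model of rank $q$.*

### 4.1. Normalization and estimates

**Lemma 4.3.** *Let $\eta'_{c,\varepsilon}$ be a smooth family defined for $|c|=1$ and $\varepsilon\ge0$. Suppose it satisfies (M1) for $|\zeta|=1$, as well as (M3) and (M4). Suppose that where $r+\varepsilon\ge1$ it equals $\operatorname{Re}(wa_c)+\beta_c$, with $a_c,\beta_c$ smooth in $c$. Then $(T,V)$ has a model of rank $q$.*

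*Proof.* Take $R>2$ as in Lemma 2.2. For $|c|=1$ put

$$
\eta_{\sqrt R\,c,\,\varepsilon}=\chi\big(\tfrac{r+\varepsilon}R\big)\,\eta'_{c,\varepsilon}.
$$

This family is equivariant under rotations and satisfies (M2)–(M4). Extend it to all nonzero parameters by (M1). Since $\mu_\zeta^*\Omega_{\zeta c,|\zeta|^2\varepsilon}=|\zeta|^2\Omega_{c,\varepsilon}$, all the conditions persist. ∎

Given a model, write $\Pi$ for $\Pi_{\Omega_{c,\varepsilon}}$. Write $\dot\eta(v)$ for the derivative of $\eta_{c,\varepsilon}$ with respect to $c$ in the direction $v\in\mathbb C^q$; it is real-linear in $v$. By (M2), both $\eta$ and $\dot\eta(v)$ vanish where $r+\varepsilon\ge|c|^2$.

**Lemma 4.4.** *Fix a model and a Riemannian metric on $T$. There are constants $C_0,\kappa>0$ such that the following hold at all points and for all parameters, with $t=|c|^2$.*

*(a) $C_0^{-1}\le(r+\varepsilon+t)\,\Pi(b_1,b_2)\le C_0$.*

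*(b) $|\eta(Z)|\le C_0t$, $\ |\Pi(\dot\eta(v),b_j)|\le C_0|v|/|c|$, and $|\Pi(\dot\eta(v),\dot\eta(v'))|\le C_0|v||v'|$.*

*(c) $\Omega_{c,\varepsilon}+\gamma$ is nondegenerate for every 2-covector $\gamma$ from $T$ with $|\gamma|\le\kappa t$.*

*Proof.* Where $r+\varepsilon\ge t$, the form $\Omega_{c,\varepsilon}$ is (2.1), and all three claims are immediate.

By (M1), each claim is invariant under applying $\mu_\zeta$, $\zeta>0$, to the point while replacing $(c,\varepsilon,v,v',\gamma)$ by $(\zeta c,\zeta^2\varepsilon,\zeta v,\zeta v',\zeta^2\gamma)$. So we may assume $|c|=1$. The remaining set of points and parameters, $\{|c|=1,\ r+\varepsilon\le1\}$, is compact. There the claims follow from (M3), (M4) and continuity. ∎

### 4.2. The case $m=1$

Give $E$ the complex coordinate $x+iy$ and take $\Theta=q\,dx\wedge dy$. By Riemann–Roch, $H^0(E,\Omega^1\otimes V^*)$ has dimension $q$. Choose a *conjugate-linear* isomorphism $c\mapsto a_c$ from $\mathbb C^q$ onto this space. Let $\beta_c$ be the unique coexact 1-form with

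$$
d\beta_c+\tfrac i2a_c\wedge\bar a_c=\Big(\int_E\tfrac i2a_c\wedge\bar a_c\Big)\,dx\wedge dy .
$$

The right side is positive for $c\ne0$. By Lemma 2.3, the family $\eta'_{c,\varepsilon}=\operatorname{Re}(wa_c)+\beta_c$ satisfies (M3) and (M4). For $|\zeta|=1$ we have $(\zeta w)a_{\zeta c}=wa_c$ and $\beta_{\zeta c}=\beta_c$, which is (M1). Lemma 4.3 gives a model of rank $q$.

### 4.3. The inductive step

Suppose $(T,V)$ has a model $\eta$ of rank $4q$. We construct a model of rank $q$ on $(T\times E,\ V\boxtimes V_E)$ for a suitable bundle $V_E\to E$. Together with §4.2, this proves Proposition 4.2.

Let $x,y$ be the coordinates on the new factor. The construction depends on a large integer $N$. The letters $C,C_1,C_2$ denote constants independent of $N$, of the parameters, and of the point.

**Step 1: data independent of $N$.** Choose concentric embedded open discs $D_0\Subset D_1\Subset D_2$ in $E$, and the following smooth objects:

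- a function $\theta_0\ge0$ supported in $D_1$, with $\int_E\theta_0=1$ and $\theta_0\ge1$ on $D_0$;
- a function $\psi:E\to[0,1]$ equal to $1$ on $D_1$ and to $0$ outside $D_2$;
- a map $f=(f_1,f_2):E\to\mathbb R^2$ equal to $(x,-y)$ on $D_2$.

The Jacobian $J_f=\partial_xf_1\,\partial_yf_2-\partial_xf_2\,\partial_yf_1$ equals $-1$ on $D_2$.

Let $V_0\to E$ have curvature $\theta_0\,dx\wedge dy$ and a parallel unit section outside $D_1$. Such a bundle exists because $\int\theta_0=1$, so the holonomy around $D_1$ is trivial. Extend that section to a smooth section $s_0$. Choose a section $s_1$, supported in $D_1$, that has no common zero with $s_0$.

Let $V_1\to E$ have curvature $dx\wedge dy$. Choose a unit section $n_1$ of $V_1\otimes\mathbb C^2$; one exists because this bundle has real rank four.

**Step 2: data depending on $N$.** Put $V_E=V_0^{\otimes N}\otimes V_1$. Its curvature is $\theta\,dx\wedge dy$, with $\theta=N\theta_0+1>0$. The unit section

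$$
n_0=\frac{(s_0^N,\ s_1^N)}{(|s_0|^{2N}+|s_1|^{2N})^{1/2}}
$$

of $V_0^{\otimes N}\otimes\mathbb C^2$ is parallel outside $D_1$. It satisfies $|\nabla n_0|\le CN$, because $\max(|s_0|,|s_1|)$ is bounded below.

For $c\in\mathbb C^q$ with $|c|=1$, define a nowhere vanishing section of $V_E\otimes\mathbb C^{4q}$ by

$$
\sigma=N^{-\psi}\,c\otimes n_0\otimes n_1 .
$$

Put $t=|\sigma|^2=N^{-2\psi}$ and $\ell=|\nabla\sigma|/|\sigma|$. Then

$$
\begin{aligned}
&\text{on }D_1: && t=N^{-2}, && \theta\le CN, && \ell\le CN;\\
&\text{off }D_1: && t\le1, && \theta=1, && \ell\le C\log N.
\end{aligned}\tag{4.2}
$$

Moreover $t=1$ off $D_2$.

**Step 3: the form.** Let $X'$ be the total space of $V\boxtimes V_E$. A unitary frame of $V_E$ over $U\subset E$, with connection form $A$, identifies $X'|_U$ with $X\times U$. The connection form of $X'$ becomes $\alpha+A$. The horizontal lifts of $\partial_x,\partial_y$ are

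$$
e_1=\partial_x-A(\partial_x)Z,\qquad e_2=\partial_y-A(\partial_y)Z,\qquad\text{and}\qquad[e_1,e_2]=-\theta Z .
$$

In this frame $\sigma$ is a map $U\to\mathbb C^{4q}\setminus\{0\}$. Let $\tilde\eta$ be the 1-form that restricts to $\eta_{\sigma(z),\varepsilon}$ on each fibre $X\times\{z\}$ and vanishes on $e_1,e_2$. By (M1) with $|\zeta|=1$, it does not depend on the frame. Put

$$
\eta'_{c,\varepsilon}=\tilde\eta+f_1b_1+f_2b_2+\beta_E .
$$

Here $b_1,b_2$ are the closed 1-forms on the old torus $T$. The 1-form $\beta_E$ on $E$ will be chosen in Step 5, independently of $c$ and $\varepsilon$. Write $d\beta_E=g\,dx\wedge dy$.

The family $\eta'$ satisfies (M1) for $|\zeta|=1$. Since $t\le1$, it equals the base form $f_1b_1+f_2b_2+\beta_E$ where $r+\varepsilon\ge1$. Let $\Omega'$ be the 2-form on $X'$ associated with $\eta'$ as in (M3). By Lemma 4.3, it remains to arrange that $\Omega'$ is nondegenerate and that $\Pi_{\Omega'}(dx,dy)>0$.

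**Step 4: reduction to a scalar inequality.** Split $TX'$ into the tangent space of the fibre $X$ and the span of $e_1,e_2$. Then $\Omega'$ has the shape of Lemma 2.1, with

$$
\begin{aligned}
\Omega&=\Omega_{\sigma,\varepsilon},\\
u_i&=\dot\eta(\nabla_i\sigma)+(\partial_if_1)\,b_1+(\partial_if_2)\,b_2,\\
h&=(r+\varepsilon)\theta+\theta\,\eta(Z)+g .
\end{aligned}
$$

Only the contribution of $d\tilde\eta$ needs comment. First, $d\tilde\eta(e_1,e_2)=-\tilde\eta([e_1,e_2])=\theta\,\eta(Z)$. Second, the restriction of $\iota_{e_i}d\tilde\eta$ to a fibre is

$$
\dot\eta(\partial_i\sigma)-A(\partial_i)\,\mathcal L_Z\eta .
$$

Differentiating (M1) along the unit circle gives $\mathcal L_Z\eta=-\dot\eta(2\pi i\sigma)$. So this restriction equals $\dot\eta(\nabla_i\sigma)$.

By Lemma 2.1 it suffices to make $K=h-\Pi(u_1,u_2)$ positive. Expanding, and using Lemma 4.4(b), we get

$$
K-g\ \ge\ (r+\varepsilon)\theta-J_f\,\Pi(b_1,b_2)-C\,(\theta t+\ell+t\ell^2)\,\mathbf 1_{\{r+\varepsilon<t\}}.\tag{4.3}
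$$

**Step 5: the gain exceeds the cost.**

*Over $D_1$.* Here $J_f=-1$. By (4.2), the last term of (4.3) has size at most $CN$. It is present only where $r+\varepsilon<t=N^{-2}$, and there Lemma 4.4(a) gives $\Pi(b_1,b_2)\ge N^2/(2C_0)$. So for large $N$ that term has size at most $\frac12\Pi(b_1,b_2)$. Hence

$$
K-g\ \ge\ (r+\varepsilon)\theta+\frac1{2C_0(r+\varepsilon+t)}\ >\ 0\qquad\text{over }D_1 .
$$

*Over $D_0$.* Here also $\theta\ge N$. The inequality of arithmetic and geometric means gives

$$
K-g\ \ge\ N(r+\varepsilon+t)+\frac1{2C_0(r+\varepsilon+t)}-Nt\ \ge\ \sqrt{2N/C_0}-1 .\tag{4.4}
$$

*Off $D_1$.* The term $-J_f\Pi(b_1,b_2)$ is positive over $D_2$. Off $D_2$ we have $t=1$, so it is bounded by Lemma 4.4(a). By (4.2), the last term of (4.3) is $O(\log^2N)$.

Altogether,

$$
K-g\ \ge\ -C_1\log^2N\qquad\text{everywhere.}\tag{4.5}
$$

Fix a smooth function $\theta_*$, independent of $N$, supported in $D_0$ and with integral $1$. Put

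$$
g=(C_1\log^2N+1)(1-\theta_*).
$$

This function has integral zero, so $g\,dx\wedge dy=d\beta_E$ for some $\beta_E$. Off $D_0$, (4.5) gives $K\ge1$. Over $D_0$, (4.4) gives

$$
K\ge\sqrt{2N/C_0}-1-C_2\log^2N,
$$

which is positive for large $N$. All these bounds are uniform in $c$, in $\varepsilon\geq0$ and in the point of $X'$. This completes the inductive step and proves Proposition 4.2. ∎

## 5. Proof of Theorem A

We use the following consequence of the holonomic approximation theorem.

**Approximation by exact forms** (Eliashberg–Mishachev [EM, §4.7]). *Let $\Sigma$ be a polyhedron of positive codimension in a Riemannian manifold, let $\omega$ be a 2-form, and let $\kappa>0$. There are an arbitrarily $C^0$-small diffeomorphism $h$ and a 1-form $\beta$ with $|d\beta-\omega|<\kappa$ near $h(\Sigma)$.*

Norms of forms below are operator norms.

**Step 1: the model.** By Proposition 4.2, fix a model $\eta$ of rank one on a bundle $V_T$ over $T=E^m$, with curvature $\Theta$ and total space $X_T$. By Moser's theorem, each factor of $(T,\Theta)$ is symplectomorphic to a flat square torus. So there is a covering $Q:\mathbb R^{2m}\to T$, whose deck transformations are translations, with $Q^*\Theta=\omega_{\rm std}$. Give $T$ the induced flat metric. Let $\kappa$ be the constant of Lemma 4.4(c).

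**Step 2: data on $B$, independent of $k$.** Choose finitely many Darboux charts $\varphi_j:U_j\to\mathbb R^{2m}$ and open sets $U_j'\Subset U_j$ that cover $B$. Choose a Riemannian metric on $B$ so small that, on each $U'_j$, the norm of a form is at least its Euclidean norm in the chart $\varphi_j$.

Triangulate $B$ so that each closed top simplex lies in some $U'_j$, and let $\Sigma$ be the $(2m-1)$-skeleton. Apply approximation by exact forms, and replace the triangulation by its image under $h$. For small $h$, each closed top simplex still lies in some $U_j'$. After multiplying by a cutoff function, we have a 1-form $\beta$ on all of $B$ with $|d\beta-\omega|<\kappa$ near $\Sigma$.

Choose a smooth function $\rho:B\to[1,\infty)$, equal to $1$ near $\Sigma$, such that $|d\beta-\omega|\le\kappa\rho^2$ everywhere. For $\tau\in[0,1]$ put

$$
\rho_\tau=\big(\tau+(1-\tau)\rho^2\big)^{1/2}.
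$$

Then $1\le\rho_\tau\le\rho$ and $\rho_1=1$. Also

$$
(1-\tau)\,|d\beta-\omega|\le\kappa\rho_\tau^2.\tag{5.1}
$$

**Step 3: inserting the model.** Let $S\subset U'_j$ be an open top simplex. The map

$$
Q\circ(\sqrt k\,\varphi_j):S\to T
$$

pulls $\Theta$ back to $k\omega$. The pullback of $V_T$ therefore has the same curvature as $V^{\otimes k}|_S$. Since $S$ is simply connected, the two are isomorphic as Hermitian bundles with connection. We obtain a local diffeomorphism $\Phi:X_k|_S\to X_T$ that preserves $r$ and $\lambda_{\rm can}$.

Define a 1-form $\hat\eta_\tau$ on $X_k|_S$ as follows. At a point over $x\in S$, it is the value of $\Phi^*\eta_{c,1}$ with $c=\rho_\tau(x)$.

By (M2) we have $\eta_{1,1}=0$. So $\hat\eta_\tau$ vanishes over a neighbourhood of $\Sigma$, and the forms on the different simplices extend by zero to one smooth 1-form on $X_k$. It is supported in $\{r\le\max\rho^2\}$, and $\hat\eta_1=0$. Consider

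$$
\begin{aligned}
\Omega_\tau&=d\big(\lambda_{\rm can}+\hat\eta_\tau+(1-\tau)k\beta\big)+\tau k\omega\\
&=d\lambda_{\rm can}+k\omega+d\hat\eta_\tau+(1-\tau)k\,(d\beta-\omega).
\end{aligned}
$$

**Step 4: $\Omega_\tau$ is symplectic for large $k$.** At a point over $x\in S$, the isomorphism $d\Phi$ identifies $\Omega_\tau$ with

$$
\Omega_{c,1}+\gamma+\delta\wedge\partial_c\eta_{c,1},\qquad c=\rho_\tau(x).\tag{5.2}
$$

Here $\partial_c$ is the derivative along real $c$. The covectors $\gamma$ and $\delta$ on $T$ correspond to $(1-\tau)k(d\beta-\omega)$ and $d\rho_\tau$ respectively. The same description holds over $\Sigma$, with $c=1$ and $\delta=0$, using any chart with $x\in U'_j$.

The map to $T$ multiplies Euclidean lengths by $\sqrt k$. So (5.1) and the choice of metric give

$$
|\gamma|\le\kappa c^2,\qquad|\delta|\le k^{-1/2}\max_{\tau,\,B}|d\rho_\tau| .
$$

By Lemma 4.4(c), $\Omega_{c,1}+\gamma$ is nondegenerate. The last term of (5.2) vanishes where $r\ge\max\rho^2$.

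The forms $\Omega_{c,1}+\gamma$, taken at points of $X_T$ with $r\le\max\rho^2$ and with $1\le c\le\max\rho$ and $|\gamma|\le\kappa c^2$, make up a compact set of nondegenerate forms. This set does not depend on $k$. On the same range the last term of (5.2) is uniformly $O(k^{-1/2})$. Hence there is $k_0$ such that $\Omega_\tau$ is symplectic for all $k\ge k_0$ and all $\tau\in[0,1]$.

**Step 5: cutting off.** Fix $k\ge k_0$. For $R>2(1+\max\rho^2)$ put

$$
\lambda_\tau=\lambda_{\rm can}+\hat\eta_\tau+\chi\big(\tfrac{r+\tau}R\big)(1-\tau)k\beta .
$$

Where $r+\tau\le R/2$, we have $d\lambda_\tau+\tau k\omega=\Omega_\tau$. Where $r+\tau\ge R/2$, the form $\hat\eta_\tau$ vanishes, and Lemma 2.2 gives nondegeneracy for large $R$. Finally, $\lambda_1=\lambda_{\rm can}$, and $\lambda_\tau=\lambda_{\rm can}$ for $r\ge R$.

In particular $d\lambda_0$ is symplectic. Its Liouville vector field is $r\partial_r$ for $r\ge R$. So $(\{r\le R+1\},\lambda_0)$ is a Liouville filling of $(Y_k,\ker\alpha)$. ∎

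## 6. Proofs of the corollaries

**Corollaries C and D.** Let $B$ be the toric Kähler manifold of $\Delta$, and let $V^*$ be its ample line bundle. Then $Y_k$ is a contact toric manifold with moment cone $\mathbb R_{\ge0}\cdot(k\Delta\times\{1\})$, and this cone determines it [L2]. Ample line bundles on toric manifolds are globally generated. So Theorems A and B give the Liouville fillings.

Oba's theorem [O] says that, for $m\ge2$ and $k>\int_B\omega^m=m!\,\mathrm{vol}(\Delta)$, the manifold $Y_k$ has no Stein fillable contact structure. This proves Corollary D. Corollary C is the case of the standard simplex, for which $\int_B\omega^m=1$. ∎

**Corollary E.** Choose $R$ such that $\lambda_\tau=\lambda_{\rm can}$ near $\{r\ge R\}$ for all $\tau$. There the circle action is Hamiltonian with moment map $r$. The symplectic cut [L3] of $d\lambda_\tau+\tau k\omega$ at $r=R$ is a path of symplectic forms on $M$, standard at $\tau=1$. Let $\Omega$ be $R^{-1}$ times the form at $\tau=0$.

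Let $B_0$ and $B_\infty$ be the zero section and the section at infinity. The form $\Omega$ restricts to $k\omega$ on $B_\infty$, is exact on $B_0$, and has area $1$ on a fibre. By the Leray–Hirsch theorem, $[\Omega]=\mathrm{PD}[B_\infty]$.

The class $\mathrm{PD}[B_0]\in H^2(M;\mathbb R)$ is nonzero. Since $B_0\cap B_\infty=\emptyset$, it restricts to zero on $B_\infty$, and its product with $[\Omega]$ vanishes. So for $m\ge2$ neither the restriction $H^2(M)\to H^2(B_\infty)$ nor the map $[\Omega]^{m-1}:H^2(M)\to H^{2m}(M)$ is injective. These are the two asserted failures. ∎

## 7. What remains open

The proof of Theorem A gives no useful value of $k_0$. In dimension five, $S^5/\mathbb Z_k$ is Liouville fillable for $k=1$ and $k\ge4$, and is not for $k=2$ [Z1, GN]. I do not decide the remaining case $k=3$.

Lines in the zero section of $\mathcal O(-k)\to\mathbb{CP}^m$ have expected complex dimension $2m-1-k$, which is negative exactly when $k\ge2m$. For $m=2$ this is the bound of Theorem B. It is natural to ask whether $S^{2m+1}/\mathbb Z_k$, for $k\geq2$, is Liouville fillable exactly when $k\ge2m$.

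## References

[BCS] J. Bowden, D. Crowley, A. Stipsicz, *The topology of Stein fillable manifolds in high dimensions I*, Proc. London Math. Soc. 109 (2014).

[BO] F. Bogomolov, B. de Oliveira, *Stein small deformations of strictly pseudoconvex surfaces*, Contemp. Math. 207 (1997).

[Bo] J. Bowden, *Exactly fillable contact structures without Stein fillings*, Algebr. Geom. Topol. 12 (2012).

[Br] M. Brunella, *Inexistence of invariant measures for generic rational differential equations in the complex domain*, Bol. Soc. Mat. Mexicana 12 (2006).

[CK] R. Chiang, Y. Karshon, *Convexity package for momentum maps on contact manifolds*, arXiv:0910.5637.

[DNS] T.-C. Dinh, V.-A. Nguyên, N. Sibony, *Unique ergodicity for foliations on compact Kähler surfaces*, arXiv:1811.07450.

[EKP] Y. Eliashberg, S. S. Kim, L. Polterovich, *Geometry of contact transformations and domains: orderability versus squeezing*, Geom. Topol. 10 (2006).

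[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Grad. Stud. Math. 48, AMS, 2002.

[Gi] E. Giroux, *Remarks on Donaldson's symplectic submanifolds*, arXiv:1803.05929.

[GN] P. Ghiggini, K. Niederkrüger, *On the symplectic fillings of standard real projective spaces*, J. Fixed Point Theory Appl. 24 (2022).

[HL] R. Harvey, H. B. Lawson, *An intrinsic characterization of Kähler manifolds*, Invent. Math. 74 (1983).

[J] J.-P. Jouanolou, *Équations de Pfaff algébriques*, Lecture Notes in Math. 708, Springer, 1979.

[L1] E. Lerman, *A convexity theorem for torus actions on contact manifolds*, Illinois J. Math. 46 (2002); arXiv:math/0012017.

[L2] E. Lerman, *Contact toric manifolds*, J. Symplectic Geom. 1 (2003); arXiv:math/0107201.

[L3] E. Lerman, *Symplectic cuts*, Math. Res. Lett. 2 (1995).

[Le] J. Lee, *Family Gromov–Witten invariants for Kähler surfaces*, Duke Math. J. 123 (2004).

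[LS] A. Lins Neto, M. Soares, *Algebraic solutions of one-dimensional foliations*, J. Differential Geom. 43 (1996).

[Ma] A. Marinković, *Symplectic fillability of toric contact manifolds*, arXiv:1501.06147.

[Mc] D. McDuff, *Symplectic manifolds with contact type boundaries*, Invent. Math. 103 (1991).

[Mi] Y. Mitsumatsu, *Anosov flows and non-Stein symplectic manifolds*, Ann. Inst. Fourier 45 (1995).

[MNW] P. Massot, K. Niederkrüger, C. Wendl, *Weak and strong fillability of higher dimensional contact manifolds*, Invent. Math. 192 (2013).

[NP] K. Niederkrüger, F. Pasquotto, *Resolution of symplectic cyclic orbifold singularities*, arXiv:0707.4141.

[O] T. Oba, *A note on Stein fillability of circle bundles over symplectic manifolds*, arXiv:2404.14028.

[Sch] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

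[Th] W. Thurston, *Some simple examples of symplectic manifolds*, Proc. Amer. Math. Soc. 55 (1976).

[Z1] Z. Zhou, *$(\mathbb{RP}^{2n-1},\xi_{\rm std})$ is not exactly fillable for $n\ne2^k$*, arXiv:2001.09718.

[Z2] Z. Zhou, *On fillings of contact links of quotient singularities*, arXiv:2208.06086.
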